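\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\m}{\boldsymbol{m}}
\newcommand{\n}{\boldsymbol{\nu}}
\newcommand{\bPhi}{\boldsymbol{\Phi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\tO}{\widetilde{O}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Breathing skyrmions on a spherical ferromagnet}
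\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the undamped Landau-Lifshitz equation on a spherical ferromagnet has breathing skyrmions for every sufficiently large normal anisotropy. These are smooth time periodic solutions of degree zero whose core radius oscillates by an arbitrarily large factor, while the helicity either oscillates or precesses through full turns. Their amplitudes fill a set of asymptotically full measure. We also obtain breathing solutions below the collapse energy $8\pi$. The proof combines a nonlocal equation for radius and helicity with a Nash-Moser iteration, in which the small divisors are controlled by a local energy estimate for spin waves.
\end{abstract}

\maketitle

\section{Introduction}
A thin spherical magnet with easy normal axis is modelled by fields $\m:\St\to\St$ with energy
\[
E(\m)=\frac12\int_{\St}\Big[|\nabla\m|^2+\kappa\big(1-(\m\cdot\n)^2\big)\Big]\dd\sigma ,
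\]
where $\n$ is the outer normal and $\kappa>0$. Its conservative dynamics is given by the Landau-Lifshitz equation
\begin{equation}\label{eq:LL}
\del_t\m=\m\times\big[\Delta_{\St}\m+\kappa(\m\cdot\n)\n\big].
\end{equation}
For large $\kappa$ the ground states are $\pm\n$ \cite{DSZ}. A skyrmion is a localized reversal of such a state. It has degree $Q=0$ and owes its stability to the curvature of the sphere \cite{Krav}. Melcher and Sakellaris \cite{MS} found minimizers with $Q=0$, $E<8\pi$ and prescribed angular momentum. These generate solutions of \eqref{eq:LL} that rotate rigidly, possibly with frequency zero. They also proposed to study motions of another kind, in which the spins precess and the skyrmion breathes at the same time.

Such motions are prominent in the physics of skyrmions, both as an internal linear mode \cite{SG} and as a mechanism of dynamic stabilization \cite{Zhou}. For planar magnets, collective coordinate models and simulations predict a regime with oscillating helicity and a regime with rotating helicity \cite{GJC,McK}. It is far from clear that these orbits survive in the field equation, because all overtones of the breathing frequency lie in the range of the spin wave spectrum. We prove that on the sphere most of them survive, in both regimes.

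Let $\bPhi(z)=(2z,1-|z|^2)/(1+|z|^2)$, $z\in\C\cup\{\infty\}$, be the stereographic parametrization. A field is called equivariant if it commutes with the rotations about the vertical axis.

\begin{theorem}
{\rm(i)} Let $A$ be a compact interval in $(0,1)$ or in $(1,\infty)$. For every sufficiently large $\kappa$ there are a measurable set $A_\kappa\subset A$, with $|A\setminus A_\kappa|\to0$ as $\kappa\to\infty$, and a strictly increasing function
\[
\Omega_\kappa(a)=\kappa\left(1-\frac{1+\min\{1,a^{-2}\}+o(1)}{\log\kappa}\right),\qquad a\in A,
\]
with the following property. For each $a\in A_\kappa$, equation \eqref{eq:LL} has a smooth equivariant solution $\m$ of degree zero and minimal period $2\pi/\Omega_\kappa(a)$. As $\kappa\to\infty$, uniformly in $a$, we have $E(\m)\to8\pi$ and
\begin{equation}\label{eq:shape}
\sup_{z,t}\left|\m(\bPhi(z),t)-\bPhi\Big(z+\frac{\zeta(t)}{\bar z}\Big)\right|\to0,
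\qquad
\zeta(t)=\frac{1+a\,e^{-i\Omega_\kappa(a)t}}{\kappa\log\kappa}.
\end{equation}

{\rm(ii)} For every sufficiently large $\kappa$ there is a set of frequencies $\Omega$ of positive measure for which \eqref{eq:LL} has a smooth equivariant solution of degree zero, minimal period $2\pi/\Omega$ and energy
\[
E(\m)=8\pi\left(1-\frac{1+o(1)}{\kappa\log\kappa}\right)<8\pi .
\]
\end{theorem}

The comparison field in \eqref{eq:shape} is the ground state $\n$ with a Belavin-Polyakov bubble of stereographic radius $|\zeta(t)|$ and helicity $\arg\zeta(t)$ inserted at the north pole. The ratio of its largest to its smallest radius is $(1+a)/|1-a|$, so the solutions in (i) are not small oscillations. For $a<1$ the helicity swings about zero. For $a>1$ it completes one turn per period, so that precession and breathing are combined as envisaged in \cite{MS,Zhou}. The excluded orbit $a=1$ passes through collapse. None of the solutions is a rigid rotation: their angular momentum is vertical and nonzero \cite{MS}, and rotations about the vertical axis fix equivariant fields.

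As far as we know, no periodic skyrmion with changing shape has been constructed before for a conservative Landau-Lifshitz equation with exchange interaction. The periodic solitons of Gustafson and Shatah \cite{GS}, like the solutions of \cite{MS}, move along orbits of a symmetry group. The periodic solutions in \cite{CLMMP,Huber} are damped and driven, and the explicit breathers in \cite{BBGM} belong to a model without exchange energy. For further results on the spherical model see \cite{GMM,Schroeder}. Static planar skyrmions are now known to be unique and symmetric \cite{DMSS}, and their logarithmic radius law was established in \cite{BMS,GW}.

In Section \ref{sec:matching} we match the core to a standing spin wave that fills the sphere. Related expansions are used for static skyrmions in \cite{KMV}, and for blow-up in the harmonic map flow in \cite{BHK,DPW}. We arrive at a nonlocal equation for $\zeta$, whose frequency turns out to depend strictly monotonically on the amplitude. It yields approximate solutions with an error smaller than any power of $\kappa^{-1}$. In Section \ref{sec:iteration} we correct them by a Newton scheme based on the separation of small divisors, an idea due to Craig and Wayne \cite{CW} and Bourgain \cite{Bourgain}; see also \cite{BBP}. The main obstacle is the exclusion of resonant frequencies. The linearized equation has a time dependent potential of size $(\kappa\log\kappa)^2$, so the usual perturbative argument for the motion of eigenvalues does not apply. In Section \ref{sec:trans} we show instead that a nearly resonant wave keeps only a small part of its energy in the core, which forces its eigenvalue to move.

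We make no claim about the stability of these solutions. The planar problem, where the overtones can radiate to infinity, is also not addressed.

\section{Notation and preliminaries}
\subsection*{Equivariant profiles}
Put $x=|z|^2/(1+|z|^2)\in[0,1]$ and $w=x(1-x)$, so that $\mathrm d\sigma=4\pi\dd x$ on functions of $x$. To $F\in C^1([0,1];\C)$ with $F(0)\ne0$ and $f=F/(1-x)\in C^1[0,1]$ we associate
\[
\m_F(\bPhi(z))=\bPhi(u),\qquad u=\frac{z+f/\bar z}{1-f}=\frac{x+F}{(1-x-F)\bar z}.
\]
This field is equivariant and $C^1$ on the whole sphere. It has degree zero, since $f$ can be deformed to $f=1$ while keeping $f(0)\neq0$. Write
\[
p=1+F_x,\qquad S=w+|F|^2 .
\]
For $z>0$, the rotation along the meridian that takes $\n$ to the north pole sends $u$ to $(u-z)/(1+zu)=F/\sqrt w$. Hence $F$ is a holomorphic coordinate on the target, with metric $4w|\mathrm dF|^2/S^2$, and $1-(\m_F\cdot\n)^2=4w|F|^2/S^2$. In degree zero the exchange energy equals $8\int_\C|u_z|^2(1+|u|^2)^{-2}$, and $|u_z|/(1+|u|^2)=w(1-x)|p|/S$. Therefore
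\begin{equation}\label{eq:energy}
E(\m_F)=8\pi\int_0^1\frac{w^2|p|^2+\kappa w|F|^2}{S^2}\dd x .
\end{equation}
Since $\m\times$ acts as multiplication by $i$, equation \eqref{eq:LL} reads $8\pi i\,wS^{-2}F_t=\delta E/\delta\bar F$. Let $\tau=\Omega t\in\R/2\pi\mathbb Z$ and $D=\kappa-i\Omega\del_\tau$. The periodic problem becomes
\begin{equation}\label{eq:F}
\FF(F):=-wF_{xx}+DF+\NN(F)=0,
\end{equation}
where
\[
\NN(F)=\frac{2p\,\big[w(\bar FF_x-F)-w'|F|^2\big]-2\kappa|F|^2F}{S}.
\]
In divergence form,
\begin{equation}\label{eq:div}
\frac{w}{S^2}\FF(F)=-\Big(\frac{w^2p}{S^2}\Big)_x+\frac w{S^2}\Big[DF-\frac{2\kappa|F|^2F+2w|p|^2F}{S}\Big].
\end{equation}
This is the variational derivative with respect to $\bar F$ of the action
\begin{equation}\label{eq:action}
\iint\Big[\frac{w^2|p|^2+\kappa w|F|^2}{S^2}-\Omega\frac{\Re(i\bar FF_\tau)}{S}\Big]\dd x\dd\tau .
\end{equation}

We look for $F=\sum_nF_n(x)e^{-in\tau}$ with real harmonics $F_n$, and call such functions \emph{reversible}. For them $\bar F=F^*$, where $F^*(\tau)=F(-\tau)$. Replacing bars by stars makes all formulas holomorphic in complex $F_n$ and $\Omega$, and we use this extension whenever complex parameters occur. All constructions below give reversible functions for real parameters and reversible data.

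\subsection*{Scales and function spaces}
Throughout, $\kappa$ is large and constants depend only on $A$. Let $\gamma$ be Euler's constant, let $\ell\sim\log\kappa$ be the large root of $\ell=\log(\kappa\ell^2)-2-2\gamma$, and put
\[
\rho=\frac1{\kappa\ell},\qquad x_0=\kappa^{-5/4},\qquad M=\ell^{9/8},\qquad N=\ell^{5/4},\qquad N_0=\exp(\ell^{6/5}).
\]
A quantity is \emph{negligible} if it is smaller than every power of $\kappa^{-1}$. For fixed $c,C>0$, the numbers $e^{-cM}$, $e^{CM}N_0^{-c}$ and $N_0^Ce^{-cN}$ are negligible.

We call $[0,x_0]$ the inner region and $[x_0,1]$ the outer region. On the latter we use the weights
\[
b=\min\big\{1-x,\ \kappa^{-1}+(w/\kappa)^{1/2},\ \kappa^{-3/4}\big\},\qquad \varpi=1+\frac1{\kappa x},
\]
which satisfy
\begin{equation}\label{eq:b}
\frac bw+\frac{\kappa b^2}{w}\lesssim\varpi\lesssim\kappa^{1/4},\qquad
\int_{x_0}^1\frac bw\lesssim\ell\kappa^{-3/4},\qquad
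\int_{x_0}^1\frac{b^2\varpi^2}{w}\lesssim\ell\kappa^{-3/2}.
\end{equation}
For a function $f(\tau,x)$ and a weight $\omega(x)$, the notation $f=O(\omega)$ on an interval means
\[
\sum_ne^{c|n|}\sup_x\frac{|f_n(x)|}{\omega(x)}\le C .
\]
We write $\tO$ if $C$ is replaced by $\ell^C$. These bounds can be multiplied, and integrated in $x$. The constant $c>0$ is small and will be decreased finitely many times, for instance to estimate $\del_\tau$.

Let $\mathcal M$ be the Banach algebra of $f\in C^1[0,1]\cap C^2(0,1]$ such that $xf''$ extends continuously to $0$. Put
\[
\XX=\{F\in\mathcal M:F(1)=0\},\qquad \YY=(1-x)\,C[0,1].
\]
Then $x\XX$ consists of the $C^2$ functions vanishing at both endpoints, and $x\YY=w\,C[0,1]$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\mathrm dx/w)$, with an average over $\tau$ where appropriate, and inner products are real. The operator $\HH=-w\del_x^2$ with form domain $H^1_0(0,1)$ has the simple eigenvalues $l(l+1)$, $l\ge1$. Its eigenfunctions are $wP_l'(2x-1)$, where $P_l$ are the Legendre polynomials.

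\subsection*{Linearization}
We use a frame that is parallel along meridians and a factorized form of the Hessian. Both devices are familiar from equivariant Schr\"odinger maps \cite{CSU,GKT}. Set
\[
B_1=\frac{F\bar p}{S},\quad B_2=\frac{\bar F\bar p}{S},\quad \theta=\log\frac wS,\quad \alpha=2\int_0^x\Im B_1,\quad T=e^{\theta+i\alpha}.
\]
Since $S/(1-x)$ is invertible in $\mathcal M$ and $\alpha\in\mathcal M$, multiplication by $T$ maps $\XX$ onto $x\XX$ and $\YY$ onto $x\YY$.

\begin{lemma}\label{lemma:lin}
With $y=2\Re(\bar Fh)/S$ we have
\begin{equation}\label{eq:conj}
T\big(\FF'(F)h-2y\FF(F)\big)=L(Th),
\end{equation}
where $L=L(F)$ is the symmetric operator
\[
L=-w(\del_x+\theta_x)(\del_x-\theta_x)+D+\VV=\HH+D+U+\VV,\qquad U=S\,(w/S)_{xx}.
\]
Here $\VV k=Vk+W\bar k$, with $V$ real valued, is determined for $k=Th$ by
\begin{equation}\label{eq:V}
\begin{split}
e^{-2\theta}\Re(\bar k\,\VV k)={}&2w\Re\big[|h|^2(\del_x+2\theta_x)B_1+h^2(\del_x+2\theta_x)B_2\big]\\
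&-(w\alpha_x^2+\Omega\alpha_\tau)|h|^2-2\kappa Sy^2+2\Omega y\Re(iF_\tau\bar h)\\
&+(w|p|^2+\kappa|F|^2)\big(3y^2-2|h|^2/S\big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Under $F\mapsto F+h$, the factor $S^{-2}$ is multiplied by $1-2y+3y^2-2|h|^2/S$ up to cubic terms. In the quadratic part of \eqref{eq:action}, the terms containing $h_x$ are
\begin{multline*}
e^{2\theta}\big[|h_x|^2-4y\Re(\bar ph_x)\big]\\
=|k_x-\theta_xk|^2-\alpha_x^2|k|^2-2e^{2\theta}\Re\big[B_1(|h|^2)_x+B_2(h^2)_x\big].
\end{multline*}
The quadratic part of the last term of \eqref{eq:action} is the integral of
\[
-\Omega wS^{-2}\Re\big[(ih_\tau-2iyF_\tau)\bar h\big],
\]
and $e^{2\theta}\Re(ih_\tau\bar h)=\Re(ik_\tau\bar k)+\alpha_\tau|k|^2$. After an integration by parts in $x$, the whole quadratic part is $2\pi\langle Lk,k\rangle$. By \eqref{eq:div} it is also the form of the symmetric operator $h\mapsto wS^{-2}(\FF'h-2y\FF)$ with respect to $\mathrm dx\dd\tau$. Polarization gives \eqref{eq:conj}.
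\end{proof}

\section{Matching of core and spin waves}\label{sec:matching}
In this section $D$ is replaced by the bounded multiplier $\kappa d$, where
\[
d_n=1-n\Omega/\kappa\quad(|n|\le N),\qquad d_n=1\quad(|n|>N).
\]
We denote the resulting version of \eqref{eq:F} by $\FF^\flat$. We consider frequencies with $\frac12\le\ell d_1\le3$, so that $d_n<0$ exactly for $2\le n\le N$. For these $n$ define $j_n>0$ and $\beta_n$ by
\[
j_n(j_n+1)=-\kappa d_n,\qquad \beta_n=\log(-d_n)+\pi\cot\pi j_n .
\]
For all other $n$ put $\beta_n=\log d_n$. Finally, let $\lambda_n=\ell+1-\beta_n$. A frequency is \emph{admissible} if
\begin{equation}\label{eq:adm}
|\sin\pi j_n|\ge\ell^{-1/8}n^{-2}\quad\text{and}\quad|\lambda_n|\ge\frac{\ell}{2\sqrt n}\qquad\text{for }2\le n\le N .
\end{equation}

\begin{lemma}\label{lemma:adm}
In a frequency interval of length at least $\kappa^{3/5}$, the proportion of inadmissible frequencies is $O(\ell^{-1/8})$.
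\end{lemma}

\begin{proof}
Since $\del_\Omega j_n\asymp\sqrt{n/\kappa}$, the distribution of $j_n$ modulo $1$ has bounded density. The first condition fails on a proportion $O(\ell^{-1/8}n^{-2})$. If the second fails, then $\pi\cot\pi j_n$ lies in a fixed subinterval of $[\ell/2,\infty)$ of length $O(\ell/\sqrt n)$. This happens on a proportion $O(\ell^{-1}n^{-1/2})$. Now sum over $n\le N$.
\end{proof}

Fix an admissible $\Omega_0$ and let $\UU$ be the complex disc $|\Omega-\Omega_0|<\kappa^{1/2}\ell^{-10}$. On $\UU$ each $j_n$ varies by $O(\ell^{-9})$, so \eqref{eq:adm} persists up to a factor $2$.

\subsection*{Free spin waves}
Let $G_n$ solve $wG_n''=\kappa d_nG_n$ with $G_n(0)=1$ and $G_n(1)=0$. We use the outer energy norm
\[
\|f\|_*^2=\int_{x_0}^1\big(|f_x|^2+\kappa|f|^2/w\big)\dd x,
\]
averaged over $\tau$ if necessary.

\begin{lemma}\label{lemma:free}
The following bounds hold uniformly in $n$ and $\Omega\in\UU$.

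{\rm(a)} On the outer region, $G_n=\tO(\kappa b)$ and $G_n'=\tO(\kappa)$. Moreover
\[
G_n(x_0)=1+\tO(\kappa^{-1/4}),\quad
G_n'(x_0)=\kappa d_n\big(\log(\kappa x_0)+2\gamma+\beta_n\big)+\tO(\kappa^{3/4}).
\]
We have $\|G_n\|_*^2=\tO(\kappa^{3/2})$ for all $n$, and $\|G_n\|_*^2=\tO(\kappa)$ for $n\le1$.

{\rm(b)} If $f$ vanishes on the inner region and $|f|\le b\varpi$ on the outer region, then $u=(\HH+\kappa d_n)^{-1}f$ satisfies
\[
u=\tO(\kappa^{-1/4}b),\qquad u'=\tO(\kappa^{-1/4}),\qquad\|u\|_*=\tO(\kappa^{-3/4}).
\]
\end{lemma}

\begin{proof}
Write $\mu=\kappa d_n=-j(j+1)$, so that $\kappa/\ell\lesssim|\mu|\lesssim\kappa N$.

(a) The derivative $G'$ solves Legendre's equation and is bounded at $x=1$. It is therefore a multiple of ${}_2F_1(-j,j+1;1;1-x)$. The expansion of this function at $x=0$ \cite[15.8.10]{DLMF} gives
\[
G'(x)=\mu\big(\log x+2\gamma+\psi(1+j)+\psi(-j)\big)+o(1)\qquad(x\to0),
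\]
where $\psi$ is the digamma function. The reflection and Stirling formulas give $\psi(1+j)+\psi(-j)=\log\kappa+\beta_n+O(|\mu|^{-1})$. Volterra iteration from $x=0$ now yields the values at $x_0$. It also yields $|G|+|G'|/\kappa\le\ell^C$ on $[x_0,|\mu|^{-1}]$.

If $\Re\mu>0$, then $|G|$ is convex, so $|G|\le1-x\le\kappa b$. The bound on $G'$ follows from $|G''|\le|\mu|/x$. The bound on $\|G\|_*$ follows from
\begin{equation}\label{eq:Gen}
\int_{x_0}^1\big(|G'|^2+\mu|G|^2/w\big)\dd x=-\bar G(x_0)G'(x_0).
\end{equation}

If $\Re\mu<0$, put $x=\sin^2(\vartheta/2)$ and $\phi=w^{-1/4}G$. Then
\[
\phi_{\vartheta\vartheta}=\Big(\mu-\frac14+\frac3{4\sin^2\vartheta}\Big)\phi,\qquad|\Im\mu|\le|\mu|^{1/2}.
\]
By Gronwall's inequality, $|\phi_\vartheta|^2+|\Re\mu||\phi|^2$ varies by a bounded factor for $|\mu|^{-1}\le x\le1-|\mu|^{-1}$. On the remaining interval, $G$ is a multiple of the solution vanishing at $1$, which converges in the variable $|\mu|(1-x)$ to a fixed solution of Bessel type. Thus $|G'|$ is bounded there by a constant times the value of $|G'|+|\mu G|$ at $1-|\mu|^{-1}$. Altogether
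\[
|G|\le\ell^C(1+\kappa w)^{1/4},\qquad |G'|\le\ell^C\kappa(1+\kappa w)^{-1/4}.
\]
Together with $G(1)=0$, this implies the remaining claims.

(b) By \eqref{eq:adm}, the distance from $-\mu$ to the spectrum of $\HH$ is at least $\ell^{-C}\kappa^{1/2}$. Hence, by \eqref{eq:b},
\[
\|u'\|_{L^2(\mathrm dx)}+\kappa^{1/2}\|u\|\le\ell^C\|f\|=\tO(\kappa^{-3/4}).
\]
It follows that $|u|\le\ell^C\min\{\kappa^{-3/4}\sqrt w,\kappa^{-1}\}$. On any interval $I$ of length $1/\kappa$,
\[
\sup_I|u'|\le\kappa^{1/2}\|u'\|_{L^2(\mathrm dx)}+\int_I\frac{|\mu u|+|f|}{w}\dd x=\tO(\kappa^{-1/4}).
\]
Finally, $|u|\le(1-x)\sup|u'|$.
\end{proof}

\subsection*{The matching condition}
For functions of $\tau$ let $\|Z\|'=\sum e^{c|n|}(1+|d_n(\Omega_0)|)|Z_n|$. Fix $a\in A\cup\{0\}$ and a small fixed ball $\mathcal Z$ about $1+ae^{-i\tau}$ in this norm. Since $a\ne1$, the real part of $1+a^2+2a\cos\tau$ has a positive lower bound on $|\Im\tau|\le2c$. By power series expansion, $\log(ZZ^*)$ is bounded and holomorphic on $\mathcal Z$, and
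\[
(x+\rho^2ZZ^*)^{-1}=O\big((x+\rho^2)^{-1}\big).
\]
For later use we include a source $\eps\Psi$, where $\Psi=O(1-x)$ takes values in $\YY$.

We repeatedly use the following consequence of Cauchy's estimate. A holomorphic map of a ball into a much smaller concentric ball has a unique fixed point, which depends holomorphically on parameters. The constructions work for every fixed small $c$, and by uniqueness they give the same functions.

\begin{lemma}\label{lemma:match}
For $Z\in\mathcal Z$, $\Omega\in\UU$ and $|\eps|<\kappa^{-2}$ there is a continuous $F$, holomorphic in these parameters, with $F(\cdot,0)=\rho Z$ and $F(\cdot,1)=0$, which solves $\FF^\flat(F)=\eps\Psi$ on each of the two regions. It satisfies
\begin{align}
&F=\rho Z+O(x),\quad F_x,\ wF_{xx}=O(1),\quad S^{-1}=O\big((x+\rho^2)^{-1}\big)&&(x\le x_0),\label{eq:inner}\\
&F=\tO(b),\quad F_x=\tO(1),\quad wF_{xx}=\tO(\kappa b),\quad S^{-1}=O(w^{-1})&&(x\ge x_0).\label{eq:outer}
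\end{align}
The derivative $F_x$ is continuous at $x_0$ if and only if
\begin{equation}\label{eq:reduced}
\lambda dZ-Z-\ell=R,\qquad R=\log(ZZ^*)\,dZ+\tO(\kappa^{-1/4}),
\end{equation}
where the remainder is holomorphic in the parameters. The inner solution and \eqref{eq:inner} extend to $|\Omega-\Omega_0|<\kappa/N$.
\end{lemma}

\begin{proof}
On the inner region put $F=\rho Z+\int_0^x(p-1)$. By \eqref{eq:div} we have to solve
\[
p=\frac{S^2}{w^2}\int_0^x\frac w{S^2}\Big[\kappa dF-\frac{2\kappa F^2F^*+2wpp^*F}{S}-\eps\Psi\Big].
\]
If $p=O(1)$, then $S=(x+\rho^2ZZ^*)(1+\tO(\kappa^{-1}))$, and the bracket equals
\[
\frac1\ell\Big(dZ-2Z\frac{\rho^2ZZ^*}{x+\rho^2ZZ^*}\Big)+\tO(\kappa^{-1/4}).
\]
Moreover
\[
\frac{(x+\rho^2)^2}{x^2}\int_0^x\frac{x'\dd x'}{(x'+\rho^2)^2}\lesssim\log(2+x/\rho^2)\lesssim\ell .
\]
So the right-hand side is $p_0+\tO(\kappa^{-1/4})$, where $p_0=O(1)$ does not depend on $p$. This gives a fixed point in the unit ball about $p_0$, also for $|\Omega-\Omega_0|<\kappa/N$. The bound on $wF_{xx}$ follows from \eqref{eq:F}. Evaluating the two elementary integrals at $x_0$, we find
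\begin{equation}\label{eq:pin}
\ell\,p(x_0-)=\Big(\log\frac{x_0}{\rho^2}-\log(ZZ^*)-1\Big)dZ-Z+\tO(\kappa^{-1/4}).
\end{equation}

On the outer region, for $Y=Y(\tau)=O(1)$, we solve
\begin{equation}\label{eq:outrep}
F=\rho\sum_nY_nG_ne^{-in\tau}+u,\qquad u=(\HH+\kappa d)^{-1}\big[\mathbf 1_{x\ge x_0}\big(\eps\Psi-\NN(F)\big)\big].
\end{equation}
If $F=\tO(b)$ and $F_x=\tO(1)$, then \eqref{eq:b} gives $S^{-1}=O(w^{-1})$ and $\NN(F)=\tO(b\varpi)$. By Lemma \ref{lemma:free} there is a fixed point, and it obeys the three bounds in part (b) of that lemma.

In particular $F(x_0+)=\rho(Y+\tO(\kappa^{-1/4}))$. Continuity at $x_0$ therefore determines $Y=Z+\tO(\kappa^{-1/4})$, and then
\[
\ell\,p(x_0+)=\ell+\big(\log(\kappa x_0)+2\gamma+\beta\big)dZ+\tO(\kappa^{-1/4}).
\]
Compare this with \eqref{eq:pin} and use $-\log(\kappa\rho^2)=\ell+2+2\gamma$.
\end{proof}

\subsection*{Amplitude and frequency}
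Write $Z=1+\xi e^{-i\tau}+Z^\perp$, where $Z_1^\perp=0$ and $\xi$ lies in a small fixed complex disc about $a$. Equation \eqref{eq:reduced} splits into
\begin{equation}\label{eq:split}
(\lambda_nd_n-1)Z_n^\perp=R_n\quad(n\ne1),\qquad (g(\Omega)-1)\,\xi=R_1,
\end{equation}
where $g=(\ell+1-\log d_1)d_1$ and $g'\sim-\ell/\kappa$. By \eqref{eq:adm},
\begin{equation}\label{eq:symbol}
|\lambda_nd_n-1|\gtrsim\frac{\ell\,(1+|d_n|)}{\min\{1+|n|,N\}^{1/2}}\qquad(n\ne1).
\end{equation}
Hence the equations with $n\ne1$ have a unique small solution $Z^\perp(\xi,\Omega,\eps)$, and $\|Z^\perp\|'\lesssim\ell^{-3/8}$. For $\eps=0$ the remaining equation is
\begin{equation}\label{eq:bif}
g(\Omega)=\Theta(\xi,\Omega):=1+R_1/\xi .
\end{equation}
If $a=0$, the shift $\tau\mapsto\tau+\pi$ shows that $R_1$ is odd in $\xi$, so $\Theta$ is holomorphic and even.

\begin{lemma}\label{lemma:twist}
Let $\eps=0$. As $\kappa\to\infty$, uniformly in all parameters, $\Theta\to1+\xi^{-2}$ if $a>1$, and
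\[
\ell(\Theta-2)\to\Gamma(\xi):=\frac12-\sum_{k\ge1}\frac{2\,\xi^{2k}}{k(k+1)(k+2)}\qquad\text{if }0\le a<1 .
\]
After decreasing $c$, for $|\Omega-\Omega_0|\le1$ we have
\begin{equation}\label{eq:dperp}
\|\del_\Omega Z^\perp\|'+|\del_\Omega\Theta|\lesssim\kappa^{-1/2}\ell^{-7/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z^0=1+\xi e^{-i\tau}$ and $\Lambda=\log(Z^0Z^{0*})$. Since $dZ\to1$, we have $R\to\Lambda$. For $|\xi|>1$ we have $\Lambda_1=1/\xi$, which gives the first claim.

For $|\xi|<1$ we have $\Lambda_0=0$ and $\Lambda_{\pm k}=(-1)^{k+1}\xi^k/k$. For fixed $n\neq1$, \eqref{eq:adm} implies $\lambda_n/\ell\to1$. After halving $c$, \eqref{eq:symbol} allows dominated convergence, and we obtain
\[
\ell Z^\perp\to\Xi=\sum_{n\ne1}\frac{\Lambda_n}{1-n}e^{-in\tau},\qquad \ell\,dZ^\perp\to\Lambda-\Lambda_1e^{-i\tau}.
\]
Using $\Lambda_0=0$ and $d_1=O(1/\ell)$, we conclude that
\[
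\ell(R_1-\xi)\to(\Xi/Z^0)_{-1}+(\Xi/Z^0)_1+(\Lambda^2)_1 .
\]
Put $\Sigma=\sum_{k\ge1}\xi^{2k-2}/(k(k+1))$. Expanding $1/Z^0$ in a geometric series, and using $\Xi_0=\Xi_1=0$, we find that the three terms equal $\xi\Sigma$, $\xi^3\Sigma$ and $-2\xi^3\Sigma$. Their sum is $\xi(1-\xi^2)\Sigma=\xi\Gamma(\xi)$. For $a=0$, division by $\xi$ is justified by the maximum principle.

To prove \eqref{eq:dperp}, differentiate the first equation in \eqref{eq:split} at fixed $\xi$. By \eqref{eq:adm},
\[
|\del_\Omega(\lambda_nd_n)|\lesssim(1+|n|)^6\kappa^{-1/2}\ell^{1/4}.
\]
This factor multiplies $R_n/(\lambda_nd_n-1)^2$. By \eqref{eq:symbol} it contributes $O(\kappa^{-1/2}\ell^{-7/4})$ once $c$ is decreased. The derivative of $R$ at fixed $Z$ is $\tO(\kappa^{-3/4})$, by Cauchy's estimate for the remainder. The term coming from the dependence of $R$ on $Z^\perp$ is absorbed by \eqref{eq:symbol}. The bound for $\Theta$ follows.
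\end{proof}

We now choose a frequency interval $J$ for each part of the Theorem. For part (i), define $\Omega_\kappa(a)$ by
\[
g(\Omega_\kappa(a))=\begin{cases}1+a^{-2},&a>1,\\ 2+\Gamma(a)/\ell,&a<1,\end{cases}
\]
and put $J=\Omega_\kappa(A)$. Since $\Gamma'<0$ on $(0,1)$, we have $\Omega_\kappa'\asymp\kappa/\ell$ or $\Omega_\kappa'\asymp\kappa/\ell^2$ on $A$, respectively. The asymptotic formula in the Theorem follows from $g\sim\ell d_1$. To $\Omega_0\in J$ we associate the amplitude $a$ with $\Omega_0=\Omega_\kappa(a)$.

For part (ii) take $a=0$. At $\xi=\eps=0$ all functions constructed above are independent of $\tau$, by uniqueness. Their $\xi$-derivatives solve linear equations with coefficients independent of $\tau$, and hence contain only the harmonics $\pm1$. Consequently $\Theta(0,\Omega)$ is unchanged if $N$ is replaced by $1$.

For $N=1$ condition \eqref{eq:adm} is void, and the construction works on the whole complex disc $|\ell d_1-2|<1$. There it gives $\Theta(0,\Omega)=2+O(1/\ell)$. So $\del_\Omega\Theta(0,\Omega)=O(1/\kappa)$ on the disc of half the radius. The real frequencies in that disc with
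\[
\kappa^{-1/3}\le\ell\big(\Theta(0,\Omega)-g(\Omega)\big)\le2\kappa^{-1/3}
\]
therefore form an interval $J$ of length $\asymp\kappa^{2/3}\ell^{-2}$.

\begin{corollary}\label{cor:approx}
Let $\Omega_0\in J$ be admissible. Then $\FF^\flat(F)=\eps\Psi$ has an $\XX$-valued solution $F^0$, holomorphic in $\Omega\in\UU$ and $|\eps|<\kappa^{-4}$, which satisfies \eqref{eq:inner}, \eqref{eq:outer} and
\begin{equation}\label{eq:residual}
\FF(F^0)-\eps\Psi=O\big(e^{-cN}(1-x)\big).
\end{equation}
For $\eps=0$ and $|\Omega-\Omega_0|\le1$, its boundary value $\rho Z$ satisfies
\begin{equation}\label{eq:dZ}
Z=1+ae^{-i\tau}+o(1),\qquad |Z_1|\gtrsim\kappa^{-1/6},\qquad\|\del_\Omega Z\|'\lesssim\kappa^{-1/2}\ell^{-3/4}.
\end{equation}
\end{corollary}

\begin{proof}
The function $g$ varies by $O(\kappa^{-1/2})$ on $\UU$. In case (i), Lemma \ref{lemma:twist} and Rouch\'e's theorem give a unique root $\xi=a+o(1)$ of \eqref{eq:bif}, with $|\del_\xi\Theta|\gtrsim1/\ell$. In case (ii),
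\[
\ell\big(\Theta(0,\Omega)-\Theta(\xi,\Omega)\big)=\big(\tfrac13+o(1)\big)\xi^2+O(\xi^4).
\]
So there is a unique small root with positive real part. It satisfies $|\xi|\asymp\kappa^{-1/6}$ and $|\del_\xi\Theta|\asymp|\xi|/\ell$. By evenness and Schwarz's lemma,
\[
\del_\Omega\Theta=O\big(\kappa^{-1}+|\xi|^2\kappa^{-1/2}\ell^{-7/4}\big).
\]
In both cases implicit differentiation and \eqref{eq:dperp} give \eqref{eq:dZ}.

A source with $|\eps|<\kappa^{-4}$ changes $R_1$ by $O(\kappa^{-2})$, so the root persists. Finally, $(D-\kappa d)F^0$ contains only harmonics $|n|>N$, which gives \eqref{eq:residual} with a smaller $c$.
\end{proof}

\begin{lemma}\label{lemma:energy}
For $\eps=0$ and real $\Omega$, the average of $E(\m_{F^0})$ over $\tau$ is $8\pi+o(1)$. In case {\rm(ii)} it is $8\pi(1-\rho+o(\rho))$.
\end{lemma}

\begin{proof}
We use \eqref{eq:energy}. On the inner region the first term contributes $O(x_0)=o(\rho)$. On the outer region, replacing $S$ by $w$ costs $\tO(\kappa^{-3/2})$, by \eqref{eq:b}. Since $\int_{x_0}^1F^0_x=-\rho Z+o(\rho)$, the average of $E/8\pi$ equals
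\[
1-2\rho Z_0+\kappa\rho^2(ZZ^*)_0\log(x_0/\rho^2)+\|F^0\|_*^2+o(\rho).
\]
By \eqref{eq:outrep} and Lemma \ref{lemma:free}, $\|F^0\|_*^2=\tO(\kappa^{-1/2})$.

In case (ii) we have $Z=1+o(1)$, $Y_0=1+o(1)$ and $Y_{\pm1}=O(\xi)$. As observed above, the other harmonics of $Y$ vanish to second order at $\xi=0$, so their sum is $O(\xi^2)$. Hence
\[
\|F^0-\rho Y_0G_0\|_*=\tO\big(\kappa^{-3/4}+\kappa^{-1/2}\xi+\kappa^{-1/4}\xi^2\big)=o(\rho^{1/2}).
\]
By \eqref{eq:Gen}, $\|G_0\|_*^2=\kappa(-\log(\kappa x_0)+O(1))$. The two logarithmic terms add up to $\kappa\rho^2\ell(1+o(1))=\rho+o(\rho)$.
\end{proof}

\section{Local energy and transversality}\label{sec:trans}
In this section $\Omega\in I_0=[\Omega_0-1,\Omega_0+1]$, and $L=L(F^0)$ is taken at $\eps=0$. A dot denotes the total derivative in $\Omega$.

\begin{lemma}\label{lemma:coeff}
We have $U,\dot U=O(\kappa^C)$, and
\begin{equation}\label{eq:theta}
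\theta_x=\frac{\rho^2}{x(x+\rho^2)}+O(r)
\end{equation}
for a weight $r\lesssim\rho^{-2}$ with $\int_0^1r\lesssim1$. The coefficients of $\VV$ and the derivatives in $\Omega$ satisfy
\begin{align*}
&\VV=O\Big(\frac{\rho}{x+\rho^2}\Big),&&\dot\VV=O(\kappa^{1/2}\ell^{1/4}),&&\dot\theta=O(\kappa^{-1/2}\ell^{-3/4})&&(x\le x_0),\\
&\VV=\tO(\kappa^{1/4}),&&\dot\VV=\tO(\kappa^{-1/4}),&&\dot\theta=\tO(\kappa^{-5/4})&&(x\ge x_0).
\end{align*}
\end{lemma}

\begin{proof}
Insert \eqref{eq:inner} and \eqref{eq:outer} into $\theta_x=w'/w-S_x/S$. On the inner region the remainder in \eqref{eq:theta} is $O(1+\rho^2(x+\rho^2)^{-2})$. On the outer region $\theta_x=\tO(\kappa^{1/4}b/w)$. This weight has integral $o(1)$, and so does the first term of \eqref{eq:theta}.

Next consider \eqref{eq:V}, and note that $w\theta_x=O(1)$. On the inner region, each of
\[
B_i,\quad w\del_xB_i,\quad w\alpha_x^2,\quad wpp^*/S,\quad \kappa F^2/S,\quad \Omega FF_\tau/S
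\]
is $O(\rho/(x+\rho^2))$, also when some factors are starred. This weight is at least $1$, and $\alpha=O(\rho\ell)$ gives $\Omega\alpha_\tau=O(1)$. On the outer region the same quantities are $\tO(\varpi)$, and $\alpha=\tO(\kappa^{-3/4})$ by \eqref{eq:b}. This proves the bounds on $\VV$. The bound on $U$ is immediate.

All these bounds hold for complex parameters. Cauchy's estimate on $\UU$ bounds $\dot U$ and the outer derivatives; here we use $\dot\theta=-\del_\Omega(FF^*)/S$. On the inner region we use Cauchy's estimate on $\mathcal Z\times\{|\Omega-\Omega_0|<\kappa/N\}$ and the chain rule. By \eqref{eq:dZ}, a total derivative then gains the factor $\kappa^{-1/2}\ell^{-3/4}$.
\end{proof}

The following lemma is the central estimate of the paper.

\begin{lemma}\label{lemma:trans}
Let $k$ be a reversible trigonometric polynomial of any degree with values in $x\XX$. If $\|k\|=1$ and $\|Lk\|\le N_0^{-1/5}$, then $\langle\dot Lk,k\rangle\le-2$.
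\end{lemma}

\begin{proof}
\emph{Step 1: the low harmonics are negligible.} Let $|n|\le2M$, and let $\varphi\in C[0,1]$ be real with $|\varphi|\le1$. Apply Corollary \ref{cor:approx} with
\[
\Psi=e^{-CM}T^{-1}w\varphi\,e^{-in\tau},
\]
where $T$ is taken at the given $\Omega$ and $\eps=0$. Differentiate \eqref{eq:residual} in $\eps$. By Cauchy's estimate and \eqref{eq:conj}, the function $\tilde k=e^{CM}T\del_\eps F^0$ satisfies $\|\tilde k\|\le\kappa^Ce^{CM}$, and $L\tilde k-w\varphi e^{-in\tau}$ is negligible.

Since $\langle k,L\tilde k\rangle=\langle Lk,\tilde k\rangle$, the integral $\int k_n\varphi\dd x$ is negligible, uniformly in $\varphi$. Thus $k_n$ is negligible in $L^1$. The $n$-th harmonic of $Lk$ gives $\|k_n'\|_{L^2(\mathrm dx)}\lesssim\|\HH k_n\|\le\kappa^C$. By interpolation $\sup|k_n|$ is negligible, and hence so is
\[
\|k_n\|^2\lesssim\sup|k_n|\,\|k_n'\|_{L^2(\mathrm dx)}.
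\]

\emph{Step 2: differential identities.} Let $P_\pm$ project onto the harmonics $\pm n>M$, and put $k^\pm=P_\pm k$ and $q^\pm=k_x^\pm-\theta_xk^\pm$. The commutator $[U,P_\pm]k$ is negligible. Indeed, each of its terms involves either a harmonic of $k$ covered by Step 1 or a harmonic of $U$ of order at least $M$. Therefore
\begin{equation}\label{eq:pm}
-w(q_x^\pm+\theta_xq^\pm)+Dk^\pm=f^\pm,
\end{equation}
where $\|f^\pm+P_\pm\VV(k^++k^-)\|$ is negligible.

Put $K^2=\kappa M/2$ and $x_1=K^{-2}>x_0$. On the range of $P_\pm$ we have $\mp D=|D|\ge K^2$. For the rest of this proof, $|\cdot|_\tau$ and $(\cdot,\cdot)$ refer to $L^2(\mathrm d\tau/2\pi)$ at fixed $x$. Define
\[
\ee^\pm=w|q^\pm|_\tau^2+(|D|k^\pm,k^\pm),\qquad\eta^\pm=(k^\pm,q^\pm),
\]
\[
\EE=\int_0^1\frac{\ee^++\ee^-}{w}\dd x,\qquad\EE_c=\int_0^{x_1}\frac{\ee^++\ee^-}{w}\dd x .
\]
Then $\EE\ge K^2/2$ and $|\eta^\pm|\le\ee^\pm/(2K\sqrt w)$. Both $\ee^\pm$ and $\eta^\pm$ vanish at the endpoints. From \eqref{eq:pm},
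\begin{align}
(\eta^\pm)'&=|q^\pm|_\tau^2+w^{-1}(Dk^\pm-f^\pm,k^\pm),\label{eq:eta}\\
(\ee^+)'&=w'|q^+|_\tau^2-2w(\theta_xq^+,q^+)+2(|D|k^+,\theta_xk^+)-2(f^+,q^+).\label{eq:e}
\end{align}
Since $|D|\asymp\kappa|n|$ for $|n|>M$, any multiplier $\phi=O(\omega)$ satisfies
\begin{equation}\label{eq:mult}
|(|D|k^\pm,\phi k^\pm)|\lesssim\omega\,\ee^\pm .
\end{equation}

Let $v(x)$ be the bound for $\VV$ in Lemma \ref{lemma:coeff}. On $[0,x_1]$ we have $v/K^2\lesssim\ell/M=o(1)$ and $v\sqrt w\lesssim1$. On $[x_1,1]$ we have $v=o(K)$. Up to a term of negligible norm, $|f^\pm|_\tau\lesssim v(\ee^++\ee^-)^{1/2}/K$. Consequently
\begin{gather}
\int_0^1\frac{|f^\pm|_\tau|k^\pm|_\tau}{w}\le o(1)\EE_c+\frac\EE K,\qquad
\int_0^{x_1}|f^+|_\tau|q^+|_\tau\lesssim\frac{\EE}{K},\label{eq:f1}\\
\int_{x_1}^{1/2}\frac{|f^+|_\tau}{\sqrt w}\Big(|q^+|_\tau+\frac{|k^+|_\tau}{w}\Big)\lesssim\EE .\label{eq:f2}
\end{gather}

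\emph{Step 3: little energy lies near the core.} We claim that
\begin{equation}\label{eq:local}
\EE_c+\int_0^1\frac{\ee^-}{w}\dd x\lesssim\frac{\ell}{K}\,\EE .
\end{equation}
Integrating \eqref{eq:eta} gives $\int_0^1\ee^-/w\le o(1)\EE_c+\EE/K$. We estimate $\ee^+$ on three intervals, moving from the equator to the pole.

On $[x_1,\frac12]$, the quantity $\tilde\ee=w^{-1/2}(\ee^+-\frac12w'\eta^+)$ is comparable to $w^{-1/2}\ee^+$. Apart from the terms with $\theta_x$ and $f^+$, its derivative equals $\eta^+/(4w^{3/2})$, by \eqref{eq:eta}, \eqref{eq:e} and $(w')^2+4w=1$. Hence $|\tilde\ee'|$ is bounded by a constant times
\[
\big(K^{-1}w^{-3/2}+\rho^2x^{-2}+r\big)\,\tilde\ee
\]
plus a constant times the integrand of \eqref{eq:f2}. The coefficient of $\tilde\ee$ has bounded integral. Gronwall's inequality gives $\tilde\ee(x_1)\lesssim\tilde\ee(x)+\EE$ on this interval. Averaging over $x\in[\frac14,\frac12]$, we obtain $\ee^+(x_1)\lesssim\EE/K$.

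Let $x_2=\delta\rho^2$ with a small fixed $\delta$. On $[x_2,x_1]$ the first term of \eqref{eq:e} is nonnegative, so
\[
(\ee^+)'\ge-C(\rho^2x^{-2}+r)\,\ee^+-2|f^+|_\tau|q^+|_\tau .
\]
By \eqref{eq:f1}, $\ee^+\lesssim\EE/K$ on this interval. We integrate against $\mathrm dx/w$, and then use \eqref{eq:eta} and $|\eta^+(x_1)|\le\ee^+(x_1)$. This gives
\[
\int_{x_2}^{x_1}\frac{\ee^+}{w}\dd x+\ee^+(x_2)+|\eta^+(x_2)|\lesssim\frac\ell K\EE+o(1)\EE_c .
\]

On $[0,x_2]$ we have $w\theta_x=1+O(\delta)$ by \eqref{eq:theta}, and $w'=1+o(1)$. For small $\delta$, \eqref{eq:eta}--\eqref{eq:mult} imply
\[
\Big(\ee^++\frac32\eta^+\Big)'\ge\frac{\ee^+}{4w}-2|f^+|_\tau|q^+|_\tau-\frac{3|f^+|_\tau|k^+|_\tau}{2w}.
\]
Integration shows that $\int_0^{x_2}\ee^+/w$ obeys the same bound. Adding the estimates and absorbing $o(1)\EE_c$ proves \eqref{eq:local}.

\emph{Step 4: the derivative.} We have $\dot L=-i\del_\tau+\dot U+\dot\VV$. Up to a negligible error we may replace $k$ by $k^++k^-$ and omit $\langle\dot Uk^+,k^-\rangle$. Integrating \eqref{eq:eta} and using \eqref{eq:local} gives $\langle|D|k^+,k^+\rangle=(\frac12+o(1))\EE$. Thus
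\[
\sum_\pm\langle i\del_\tau k^\pm,k^\pm\rangle\ge\frac{\langle|D|k^+,k^+\rangle-\langle|D|k^-,k^-\rangle}{\Omega}=\Big(\frac12+o(1)\Big)\frac\EE\kappa .
\]
The factorization of $\HH+U$, an integration by parts and \eqref{eq:pm} give
\begin{align*}
\langle\dot Uk^\pm,k^\pm\rangle&=-2\int_0^1(\dot\theta_xk^\pm,q^\pm)\dd x\\
&=2\int_0^1\Big[(\dot\theta q^\pm,q^\pm)+\frac{(\dot\theta k^\pm,Dk^\pm-f^\pm)}{w}\Big]\dd x .
\end{align*}
By Lemma \ref{lemma:coeff}, $\dot\VV/K^2$ satisfies the same bounds as $\dot\theta$. By \eqref{eq:mult} and \eqref{eq:local}, the contribution of $\dot U+\dot\VV$ is therefore at most
\[
C\kappa^{-1/2}\ell^{-3/4}\EE_c+\ell^C\kappa^{-5/4}\EE\lesssim\frac{\ell^{1/4}}{\sqrt M}\,\frac\EE\kappa=o(1)\frac\EE\kappa .
\]
Hence $\langle\dot Lk,k\rangle\le-\EE/(3\kappa)\le-M/12$.
\end{proof}

\section{Iteration and existence}\label{sec:iteration}
It remains to correct $F^0$ to an exact solution. For integers $s\ge0$ put
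\[
\|f\|_s=\sum_n(1+|n|)^s\|f_n\|_{\bullet}.
\]
The spatial norm $\|\cdot\|_\bullet$ is that of $\XX$ for profiles, of $\YY$ for residuals, of $x\XX$ or $x\YY$ for their products with $T$, and of $C[0,1]$ for the coefficients of $\BB=U+\VV$. In this section $\lesssim$ allows a factor $\kappa^{C(s)}$. For fixed $s$ this factor is $N_0^{o(1)}$.

We only consider $|\Omega-\Omega_0|\le2$ and profiles with $\|F-F^0\|_{49}\le N_0^{-1}$. Apart from derivatives and fixed weights, all our expressions are polynomials in $F/(1-x)$, its star, $(1-x)/S$ and $e^{\pm i\alpha}$. These quantities are bounded by powers of $\kappa$ at $F^0$, and hence also at $F$. The product rule and interpolation give
\begin{equation}\label{eq:tame}
\begin{gathered}
\|\FF(F)\|_s+\|\BB\|_s\lesssim1+\|F\|_{s+1},\qquad\|T^{\pm1}f\|_s\lesssim\|f\|_s+\|F\|_s\|f\|_0,\\
\|\FF(F+h)-\FF(F)-\FF'(F)h\|_0\lesssim\|h\|_0^2 .
\end{gathered}
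\end{equation}
Let $N_j=N_0^{(3/2)^j}$, and let $\Pi_j$ project onto the harmonics $|n|\le N_j$.

\begin{lemma}\label{lemma:tame}
Suppose that $\Pi_jL(F)\Pi_j$ has an inverse of norm at most $2N_j^3$ in $L^2(\mathrm d\tau\dd x/w)$. If $f=\Pi_jf$ takes values in $x\YY$, then $k=(\Pi_jL\Pi_j)^{-1}f$ takes values in $x\XX$, and
\[
\|k\|_s\lesssim N_j^{11}\Big(\|f\|_s+\big(N_j^{s/2}+\|\BB\|_s\big)\|f\|_0\Big).
\]
\end{lemma}

\begin{proof}
We first measure the harmonics of $k$ and $f$ in $L^2(\mathrm dx/w)$. Split $\BB=\BB'+\BB''$, where the coefficients of $\BB'$ contain the harmonics of order at most $N_j^{1/8}$. Then $\|\BB''\|_0\le N_j^{-6}\|\BB\|_{48}\lesssim N_j^{-6}$. So $L'=\Pi_j(\HH+D+\BB')\Pi_j$ has an inverse of norm at most $4N_j^3$.

Suppose that $L'u=\phi$, where $\phi$ consists of a single harmonic $m$, and let $2\max\{|m|,N_j^{1/2}\}\le|n|\le N_j$. Consecutive eigenvalues of $\HH$ of size $\asymp\kappa|n|$ are at distance $\asymp(\kappa|n|)^{1/2}$, which is much larger than $\kappa N_j^{1/5}$. We can therefore choose $\bar n\in[0.6|n|,0.9|n|]$ such that
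\[
\|(\HH+\kappa-\Omega l)^{-1}\|\le N_j^{-1/5}\qquad\text{whenever }\big||l|-\bar n\big|\le N_j^{1/5}.
\]
For these $l$ we have $\phi_l=0$, and hence
\[
\|u_l\|\le\tfrac12\max\big\{\|u_{l'}\|:\big||l'|-|l|\big|\le N_j^{1/8}\big\}.
\]
Iteration gives $\|u_l\|\le2^{2-N_j^{3/40}}\|u\|$ for $||l|-\bar n|\le N_j^{1/8}$.

Let $u^>$ be the part of $u$ with $|l|>\bar n$. Then $L'u^>$ is a commutator with $\BB'$ that involves only the harmonics just estimated. Applying the inverse of $L'$, we get $\|u_n\|\le\exp(-N_j^{1/20})\|\phi\|$. For the other pairs $(n,m)$ we use the bound $4N_j^3$. Summation yields, for any $\phi$,
\[
\|(L')^{-1}\phi\|_s\lesssim N_j^4\big(\|\phi\|_s+N_j^{s/2}\|\phi\|_0\big).
\]

We apply this to $\phi=f-\Pi_j\BB''k$, using
\[
\|\BB''k\|_s\lesssim N_j^{-6}\|k\|_s+\|\BB\|_s\|k\|_0,\qquad\|k\|_0\lesssim N_j^4\|f\|_0 .
\]
The term with $\|k\|_s$ can be absorbed unless $N_j\le\kappa^{C(s)}$, and in that case $\|k\|_s\lesssim\|k\|_0$. This proves the estimate in the $L^2$-based norms, with $N_j^8$ in place of $N_j^{11}$.

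Finally, use the equation $-wk_{xx}=f-Dk-\Pi_j\BB k$ three times. The first use bounds the harmonics in $H_0^1$, so they are $O(\sqrt w)$. The second bounds $k_{xx}$ in $L^1$, so they lie in $x\YY$. The third bounds them in $C^2$. Each step costs a factor $N_j$ and a term $\|\BB\|_s\|k\|_0$.
\end{proof}

\subsection*{Newton scheme}
We construct closed sets $I_0\supset I_1\supset\dots$, complex neighbourhoods $\UU_j$ of $I_j$, and profiles $F^j$ holomorphic on $\UU_j$. Let $\UU_0$ be the neighbourhood of $I_0$ of radius $1$. Given $F^j$, put $L_j=\Pi_jL(F^j)\Pi_j$ and
\[
I_{j+1}=\{\Omega\in I_j:\|L_j^{-1}\|\le N_j^3\}.
\]
Let $\UU_{j+1}$ be the neighbourhood of $I_{j+1}$ of radius $N_j^{-5}$. With $T$ taken at $F^j$, define on $\UU_{j+1}$
\[
k^j=-L_j^{-1}\Pi_jT\FF(F^j),\qquad h^j=T^{-1}k^j,\qquad F^{j+1}=F^j+h^j .
\]
Put $\sigma_j=\sup_{\UU_j}\|\FF(F^j)\|_0$ and $H_j(s)=1+\sup_{\UU_j}\|F^j\|_{s+1}$. We prove by induction that
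\begin{equation}\label{eq:ind}
\sigma_j\le N_j^{-100},\qquad H_j(400)\le N_j^{200},\qquad\|h^i\|_{49}\le N_i^{-10}\quad(i<j).
\end{equation}

For $j=0$ this follows from Corollary \ref{cor:approx}. Assume \eqref{eq:ind} at step $j$. Cauchy's estimate for the $h^i$ gives $\|\del_\Omega F^j\|_1\le\kappa^C$ on $\UU_{j+1}$, and thus $\|\del_\Omega L_j\|\le2N_j$. Hence $\|L_j^{-1}\|\le2N_j^3$ on $\UU_{j+1}$, and Lemma \ref{lemma:tame} applies. By \eqref{eq:conj},
\[
\FF(F^j)+\FF'(F^j)h^j=T^{-1}(1-\Pi_j)\big(T\FF(F^j)+\BB k^j\big)+2y\FF(F^j).
\]
Together with \eqref{eq:tame}, this gives $\|h^j\|_{49}\lesssim N_j^{60}\sigma_j$ and, for every $s$,
\begin{equation}\label{eq:rec}
\begin{split}
H_{j+1}(s)&\lesssim N_j^{12}\big(H_j(s)+N_j^{s/2}\big),\\
\sigma_{j+1}&\lesssim N_j^{22}\sigma_j^2+N_j^{11-s}\big(H_j(s)+N_j^{s/2}\big).
\end{split}
\end{equation}
Taking $s=400$ closes the induction.

For $\Omega\in I_\infty=\bigcap I_j$, the $F^j$ converge to a reversible solution $F$ of \eqref{eq:F}, and $\|F-F^0\|_{49}$ is negligible.

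To see that $F$ is smooth in $\tau$, fix $\kappa$. The first line of \eqref{eq:rec} gives $H_j(s)\le C_sN_j^{s/2}$ for all $s\ge400$. The second line then improves any bound $\sigma_j\le CN_j^{-\nu}$ with $\nu\ge100$ to the exponent $(4\nu-44)/3$. So $\sigma_j$ and $\|h^j\|_0$ decay faster than any power of $N_j$. Since $\|h^j\|_s^2\le\|h^j\|_0\|h^j\|_{2s}$, the series $\sum h^j$ converges in every norm.

Thus $\m=\m_{F(\Omega t,\cdot)}$ and all its time derivatives are $C^1$ on $\St$. The equation
\[
\Delta_{\St}\m=-|\nabla\m|^2\m-\m\times\del_t\m-\kappa(\m\cdot\n)\big(\n-(\m\cdot\n)\m\big)
\]
holds away from the poles, and therefore weakly on $\St$. Elliptic regularity, applied to this equation and its time derivatives, shows that $\m$ is a smooth solution of \eqref{eq:LL}.

\begin{lemma}\label{lemma:measure}
We have $|I_0\setminus I_\infty|\le4/N_0$.
\end{lemma}

\begin{proof}
Choose smooth cutoffs $0\le\chi_i\le1$, supported in $\UU_{i+1}\cap\R$ and equal to $1$ on $I_{i+1}$, with $|\chi_i'|\le CN_i^5$. Then $\tilde F=F^0+\sum_{i<j}\chi_ih^i$ is smooth in $\Omega\in I_0$ and equals $F^j$ on $I_j$. By \eqref{eq:ind} and Cauchy's estimate, the operator $\tilde L=L(\tilde F)$ satisfies
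\begin{equation}\label{eq:close}
\|\tilde L-L(F^0)\|+\|\del_\Omega(\tilde L-L(F^0))\|\le N_0^{-1},
\end{equation}
provided the supports are taken within half the radius of $\UU_{i+1}$.

Let $k$ be a normalized reversible eigenvector of $\Pi_j\tilde L\Pi_j$ whose eigenvalue has modulus at most $1/N_j$. As in Lemma \ref{lemma:tame}, it takes values in $x\XX$. We claim that
\[
\langle\del_\Omega\tilde L\,k,k\rangle\le-1 .
\]
The negative harmonics of the eigenvalue equation give $\sum_{n<0}|n|\|k_n\|^2\le\kappa^C$. Hence
\[
\langle\del_\Omega\tilde L\,k,k\rangle\le-\sum_n|n|\|k_n\|^2+\kappa^C .
\]
This proves the claim if the sum is at least $N_j^{1/2}$. Otherwise the part of $k$ with $|n|>N_j/2$ has norm at most $2N_j^{-1/4}$, and so $\|(1-\Pi_j)\tilde Lk\|\le\kappa^CN_j^{-1/4}$. By \eqref{eq:close}, $\|L(F^0)k\|\le N_0^{-1/5}$. The claim now follows from Lemma \ref{lemma:trans} and \eqref{eq:close}.

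The ordered eigenvalues of $\Pi_j\tilde L\Pi_j$ are Lipschitz on $I_0$. Almost everywhere, each has derivative $\langle\del_\Omega\tilde Lk,k\rangle$ for some associated normalized eigenvector. So each lies in $[-N_j^{-3},N_j^{-3}]$ only on an interval of length at most $2N_j^{-3}$.

By the min-max principle and the spectrum of $\HH$, at most $\kappa^CN_j^{3/2}\le N_j^2$ of these eigenvalues ever drop below $1$. Thus $|I_j\setminus I_{j+1}|\le2/N_j$, and we sum over $j$.
\end{proof}

\subsection*{Proof of the Theorem}
Let $J$ be the interval chosen in Section \ref{sec:matching} for either part. Take a maximal $1$-separated set of admissible frequencies $\Omega_0\in J$. There are at most $|J|+1$ of them, and the corresponding intervals $I_0$ cover all admissible frequencies in $J$. By Lemmas \ref{lemma:adm} and \ref{lemma:measure}, the sets $I_\infty$ cover all but a proportion $O(\ell^{-1/8})$ of $J$.

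For each covered frequency we have a smooth equivariant solution of degree zero whose profile differs negligibly from $F^0$. By \eqref{eq:dZ}, the first harmonic of $F(\cdot,0)$ does not vanish, so the minimal period is $2\pi/\Omega$. The energy is conserved, and is therefore given by Lemma \ref{lemma:energy}. This proves (ii).

For (i), let $A_\kappa$ be the preimage of the covered set under $\Omega_\kappa$. Since $\Omega_\kappa'$ varies by a bounded factor on $A$, we have $|A\setminus A_\kappa|\to0$. On each $I_0$ the parameter $a$ varies by $o(1)$. Hence \eqref{eq:inner} and \eqref{eq:dZ} give $F=(1+o(1))(1-x)\zeta(t)$ on the inner region. On the outer region, both $F/\sqrt w$ and $(1-x)\zeta/\sqrt w$ tend to zero uniformly, by \eqref{eq:outer} and \eqref{eq:b}.

Since $F/\sqrt w$ is a stereographic coordinate of $\m_F$, the solution is uniformly $o(1)$-close to
\[
\m_{(1-x)\zeta}=\bPhi\Big(\frac{z+\zeta/\bar z}{1-\zeta}\Big).
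\]
As $\zeta\to0$, this implies \eqref{eq:shape}. \qed

\begin{thebibliography}{99}

\bibitem{BBGM} B.~Barton-Singer, S.~Bolognesi, S.~B. Gudnason and R.~Menta, Moduli spaces and breather dynamics of analytic solutions in Heisenberg exchange-free chiral magnets, arXiv:2412.20336.

\bibitem{BHK} J.~B. van den Berg, J.~Hulshof and J.~R. King, Formal asymptotics of bubbling in the harmonic map heat flow, \emph{SIAM J. Appl. Math.} 63 (2003).

\bibitem{BMS} A.~Bernand-Mantel, C.~B. Muratov and T.~M. Simon, A quantitative description of skyrmions in ultrathin ferromagnetic films and rigidity of degree $\pm1$ harmonic maps from $\R^2$ to $\St$, \emph{Arch. Ration. Mech. Anal.} 239 (2021).

\bibitem{BBP} M.~Berti, P.~Bolle and M.~Procesi, An abstract Nash-Moser theorem with parameters and applications to PDEs, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27 (2010).

\bibitem{Bourgain} J.~Bourgain, Construction of periodic solutions of nonlinear wave equations in higher dimension, \emph{Geom. Funct. Anal.} 5 (1995).

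\bibitem{CLMMP} A.~Capella, V.~Linse, C.~Melcher, L.~Morales and R.~G. Plaza, Time-periodic oscillating N\'eel walls in ferromagnetic thin films, arXiv:2602.11420.

\bibitem{CSU} N.-H. Chang, J.~Shatah and K.~Uhlenbeck, Schr\"odinger maps, \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{CW} W.~Craig and C.~E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{DPW} J.~D\'avila, M.~del Pino and J.~Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, \emph{Invent. Math.} 219 (2020).

\bibitem{DMSS} G.~Di Fratta, C.~B. Muratov, T.~M. Simon and V.~V. Slastikov, Uniqueness and radial symmetry of magnetic skyrmions, arXiv:2611.02141.

\bibitem{DSZ} G.~Di Fratta, V.~Slastikov and A.~Zarnescu, On a sharp Poincar\'e-type inequality on the 2-sphere and its application in micromagnetics, \emph{SIAM J. Math. Anal.} 51 (2019).

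\bibitem{GJC} D.~A. Garanin, R.~Jaafar and E.~M. Chudnovsky, Breathing mode of a skyrmion on a lattice, arXiv:1906.09212.

\bibitem{GKT} S.~Gustafson, K.~Kang and T.-P. Tsai, Schr\"odinger flow near harmonic maps, \emph{Comm. Pure Appl. Math.} 60 (2007).

\bibitem{GMM} S.~Gustafson, D.~Meinert and C.~Melcher, Saddle point configurations for spherical ferromagnets, arXiv:2509.05159.

\bibitem{GS} S.~Gustafson and J.~Shatah, The stability of localized solutions of Landau-Lifshitz equations, \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{GW} S.~Gustafson and L.~Wang, Co-rotational chiral magnetic skyrmions near harmonic maps, \emph{J. Funct. Anal.} 280 (2021).

\bibitem{Huber} A.~Huber, Periodic solutions for the Landau-Lifshitz-Gilbert equation, arXiv:1006.4765.

\bibitem{KMV} S.~Komineas, C.~Melcher and S.~Venakides, The profile of chiral skyrmions of small radius, \emph{Nonlinearity} 33 (2020).

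\bibitem{Krav} V.~P. Kravchuk et al., Topologically stable magnetization states on a spherical shell: curvature-stabilized skyrmions, \emph{Phys. Rev. B} 94 (2016), 144402.

\bibitem{McK} B.~F. McKeever et al., Characterizing breathing dynamics of magnetic (anti-)skyrmions within the Hamiltonian formalism, arXiv:1811.09949.

\bibitem{MS} C.~Melcher and Z.~N. Sakellaris, Curvature-stabilized skyrmions with angular momentum, \emph{Lett. Math. Phys.} 109 (2019), 2291--2304.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem{Schroeder} H.~Schroeder, \emph{Symmetry of skyrmions on the sphere}, Dissertation, RWTH Aachen University, 2024.

\bibitem{SG} C.~Sch\"utte and M.~Garst, Magnon-skyrmion scattering in chiral magnets, \emph{Phys. Rev. B} 90 (2014), 094423.

\bibitem{Zhou} Y.~Zhou et al., Dynamically stabilized magnetic skyrmions, \emph{Nat. Commun.} 6 (2015), 8193.

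\end{thebibliography}

\end{document}
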